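\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\fr}{\mathfrak}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title[Harmonic spinors and the discrete series]{Harmonic spinors and the discrete series\\ of arbitrary Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We show that every square-integrable irreducible representation of a Lie group is the space of $L^2$ harmonic spinors on a coadjoint orbit, for a suitable invariant metric. This gives a bijection between orbit data and the discrete series. The group need not be unimodular, algebraic, connected or of type I. We also prove the Kostant--Langlands statement on $L^2$-cohomology for high powers of a line bundle, for every Lie group and every invariant pseudo-K\"ahler structure on an orbit with compact stabilizer. As an application, we realize the whole discrete series of the automorphism group of a five-dimensional non-symmetric bounded homogeneous domain on the domain itself.
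\end{abstract}
\maketitle

\section{Introduction}
Holomorphic sections of a positive equivariant line bundle produce irreducible unitary representations in many classical situations, such as the Borel--Weil theorem, the holomorphic discrete series and the Bargmann--Fock model. Building on work of Ishi \cite{Is}, Arashi \cite{Ar} classified the unitary representations in holomorphic sections for algebraic groups acting transitively on a bounded homogeneous domain. Already for these groups, holomorphic sections miss many square-integrable representations (see Section \ref{sec:app}). For semisimple groups, Kostant and Langlands proposed to use harmonic forms instead. We study their problem for an arbitrary Lie group.

Let $G$ be a second countable Lie group, and let $Z$ be a closed central subgroup, possibly trivial. The \emph{discrete series} of $G$ modulo $Z$ is the set of classes of irreducible subrepresentations of $\Ind_Z^G\chi$, where $\chi$ runs over the unitary characters of $Z$. These are the irreducible unitary representations having a nonzero matrix coefficient which is square-integrable over $G/Z$ \cite{DM}.

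\begin{definition}
We call $f\in\fr g^*$ \emph{elliptic} if its stabilizer $G(f)$ is compact modulo $Z$. We call it \emph{regular elliptic} if, in addition, $\fr g(f)/\fr z$ is abelian.
\end{definition}

The orbit $G/G(f)$ of an elliptic form is oriented by the symplectic form $\omega(X,Y)=f([X,Y])$, and it has invariant Riemannian metrics. Let $\widetilde G(f)$ be the double cover of $G(f)$ pulled back from $\mathrm{Spin}(\fr g/\fr g(f))$. It does not depend on the metric. Let $X(f)$ be the set of classes of irreducible unitary representations $\tau$ of $\widetilde G(f)$ with
\[
\tau(-1)=-\mathrm{id},\qquad d\tau(X)=if(X)\,\mathrm{id}\quad(X\in\fr g(f)).
\]
Let $S$ be the spin module. The Levi-Civita connection and the form $if$ define a connection on $G\times_{G(f)}(S\otimes\tau)$, and hence a Dirac operator. Its $L^2$-kernel $\cH(f,\tau)$ is a unitary representation of $G$. We ask:
\begin{enumerate}
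\item[(Q1)] When is $\cH(f,\tau)$ nonzero and irreducible?
\item[(Q2)] Which of these representations are equivalent, and do they exhaust the discrete series?
\end{enumerate}

The model for an answer is the following theorem.

\begin{theorem}[Schmid \cite{Sc}, Parthasarathy \cite{Pa}, Atiyah and Schmid \cite{AS}]
Let $G$ be connected and semisimple with finite center. Every discrete series representation of $G$ is the $L^2$-Dolbeault cohomology of a line bundle over a regular elliptic orbit. It is also the $L^2$-kernel of a twisted Dirac operator on the symmetric space of $G$.
\end{theorem}

Wolf \cite{W1,W2} extended these realizations to reductive groups with infinite center; see also \cite{CHW}. Moscovici and Verona \cite{MV} studied nilpotent groups. Rosenberg \cite{Ro} proved the $L^2$-cohomology statement for nilpotent groups and for a large class of other unimodular groups. Rosenberg and Vergne \cite{RV} treated solvable groups, under hypotheses on the polarization and the parameter. For unimodular groups one also has the $L^2$-index theorem of Connes and Moscovici \cite{CM} and the related $K$-theoretic results \cite{CEN}.

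Two difficulties arise in general. A non-unimodular group has no Plancherel trace, so the index theorem does not apply. Moreover, an orbit may have no invariant complex structure. Our first theorem answers (Q1) and (Q2) with no hypothesis on the group.

\begin{theorem}[see Theorems \ref{param} and \ref{real}]\label{A}
There is a bijection $(f,\tau)\mapsto\pi_{f,\tau}$ from the set of $G$-conjugacy classes of pairs with $f$ regular elliptic and $\tau\in X(f)$ onto the discrete series of $G$ modulo $Z$, with the following property. Every regular elliptic orbit $G/G(f)$ has a nonempty open set of invariant metrics for which, for all $\tau\in X(f)$,
\begin{enumerate}
\item[(i)] $\cH(f,\tau)$ is equivalent to $\pi_{f,\tau}$;
\item[(ii)] all $L^2$ harmonic spinors have the same chirality, and $0$ is isolated in the spectrum of the Dirac operator.
\end{enumerate}
\end{theorem}

The metric cannot be arbitrary: for the Iwasawa subgroup of $SU(2,1)$, even the Bergman metric can fail (Remark \ref{fail}). The choice becomes irrelevant when $f$ is replaced by a large multiple. This gives a theorem on $L^2$-cohomology.

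\begin{theorem}[see Section \ref{sec:proofs}]\label{B}
Let $f$ be elliptic, not necessarily regular, and fix any invariant metric on $G/G(f)$. The following hold for all sufficiently large real $\ell$ and all $\tau\in X(\ell f)$.
\begin{enumerate}
\item[(i)] $\cH(\ell f,\tau)$ is an irreducible discrete series representation. If $f$ is regular, it is $\pi_{\ell f,\tau}$.
\item[(ii)] Suppose that the metric is Hermitian for an invariant complex structure $I$ and that $\omega$ has type $(1,1)$. Let $q$ be the number of negative eigenvalues of the Hermitian form $\omega(X,IX)$. Let $\mathcal L_\tau$ be the holomorphic bundle defined by $\tau$ and $i\ell f$, twisted by the square root of the canonical bundle. Then $\bar\partial$ has closed range on $\mathcal L_\tau$-valued $L^2$ forms of type $(0,*)$, and
\[
H^{0,k}_{(2)}(G/G(f),\mathcal L_\tau)\simeq\begin{cases}\cH(\ell f,\tau)&(k=q),\\0&(k\ne q).\end{cases}
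\]
\end{enumerate}
\end{theorem}

No compatibility between $I$ and the normal subgroups of $G$ is required.

The parametrization in Theorem \ref{A} belongs to the orbit method. Classifications of the discrete series are due to Harish-Chandra \cite{HC} for semisimple groups, Duflo and Ra\"{\i}s \cite{DR} for exponential groups, Anh \cite{An} for connected unimodular groups, and Duflo \cite{D2} for almost algebraic groups. We define $\pi_{f,\tau}$ by a recursion over normal subgroups, following Mackey \cite{Ma} and Duflo \cite{D1}. The main new point is that each step of this recursion is a norm resolvent limit of Dirac operators on the orbit, as the metric degenerates (Proposition \ref{step}). The analysis uses ideas from Witten's deformation \cite{Wi}, adiabatic limits \cite{BC}, and the spectral gap for high powers of a line bundle \cite{MM}. The semisimple theory is used as an input.

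The paper is organized as follows. Section \ref{sec:dirac} contains general estimates for Dirac operators. In Section \ref{sec:normal} we define $\pi_{f,\tau}$ and show that we obtain a bijection. In Section \ref{sec:exist} we prove Theorems \ref{A} and \ref{B}. Section \ref{sec:app} treats bounded homogeneous domains.

\section{Dirac operators on elliptic orbits}\label{sec:dirac}
Lie algebras are denoted by the corresponding Fraktur letters, and $G^0$ is the identity component of $G$. Representations are unitary and separable, and $[\rho:\pi]$ is the multiplicity of an irreducible representation $\pi$ in $\rho$.

\subsection{General theory}
The following setting is convenient for induction. We reduce the setting of the introduction to it in Section \ref{sec:proofs}.

\begin{definition}
A \emph{pair} $(G,Z)$ is a Lie group $G$ with a closed normal subgroup $Z$ such that $\Ad(Z)=1$ and $\fr z=\R Z_0$, where $Z_0\neq0$ is a given vector fixed by $\Ad(G)$. A \emph{character of level} $\ell$ is a $G$-invariant unitary character $\chi$ of $Z$ with $d\chi(Z_0)=i\ell$.
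\end{definition}

We always take $\ell\ge1$, and we put $\eps=\ell^{-1/2}$. Let $\cR(G,\chi)$ be the class of subrepresentations of multiples of $\Ind_Z^G\chi$, and let $\widehat G_\chi$ be the set of classes of its irreducible members. When $\chi$ is fixed, we may divide by $\ker\chi$ and assume that $Z$ is a central circle.

For a pair we only consider forms with $f(Z_0)=1$. Let $f$ be elliptic, and put $K=G(f)$. Choose a $K$-invariant complement $\fr m\subset\ker f$ of $\fr k$ in $\fr g$, a $K$-invariant inner product on $\fr m$, and an orthonormal basis $(e_a)$. Given a Clifford action $\gamma$ of $\fr m$, put
\[
s(\alpha)=\frac14\sum_{a\ne b}\langle\alpha e_a,e_b\rangle\,\gamma(e_b)\gamma(e_a)\qquad(\alpha\in\mathrm{End}(\fr m)).
\]
On skew-symmetric $\alpha$ this is the spin representation.

\begin{definition}
A \emph{spinor module} for $(f,\chi)$ is a finite-dimensional representation $W$ of $K$ with a $K$-equivariant linear map $\gamma$ from $\fr m$ to the Hermitian operators on $W$, such that $\gamma(X)^2=|X|^2$, the group $Z$ acts by $\chi^{-1}$, and every $X\in\fr k$ acts by $s(\ad X|_{\fr m})-i\ell f(X)$.
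\end{definition}

The complex Clifford algebra of $\fr m$ is $\mathrm{End}(S)$. Hence the irreducible spinor modules are the complex conjugates $\overline{S\otimes\tau}$, with $\tau\in X(\ell f)$ and $\tau|_Z=\chi$. We denote the set of their classes by $X(f,\chi)$. It is independent of $\fr m$ and of the metric. Let $\Gamma$ be the chirality involution of $W$, a scalar multiple of $\prod_a\gamma(e_a)$.

Let $\rho\in\cR(G,\chi)$. On smooth vectors put $p(X)=\eps(-i\,d\rho(X)-\ell f(X))$ for $X\in\fr g$. Then
\begin{equation}\label{comm}
[p(X),p(Y)]=-i\omega(X,Y)-i\eps\,p([X,Y]).
\end{equation}
A smooth vector $\psi$ of $(\cH_\rho\otimes W)^K$ satisfies
\begin{equation}\label{kinv}
p(X)\psi=i\eps\,s(\ad X|_{\fr m})\psi\qquad(X\in\fr k).
\end{equation}
Put $c_{ab}^c=\langle[e_a,e_b]_{\fr m},e_c\rangle$. On such vectors we define
\begin{equation}\label{dirac}
D(\rho)=\sum_ap(e_a)\gamma(e_a)+\eps\kappa,\qquad
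\kappa=\frac i8\sum_{a,b,c\ \mathrm{distinct}}c_{ab}^c\,\gamma(e_a)\gamma(e_b)\gamma(e_c).
\end{equation}
This operator is odd, that is, it anticommutes with $\Gamma$.

\begin{lemma}\label{geom}
If $\rho$ is the right regular representation on the functions with $\varphi(gz)=\chi(z)\varphi(g)$, then $D(\rho)$ is $\eps$ times the Dirac operator of $G\times_KW$. For every $\rho\in\cR(G,\chi)$, the operator $D(\rho)$ is essentially self-adjoint, and it depends only on the metric on $\fr g/\fr k$, not on $\fr m$.
\end{lemma}
\begin{proof}
Let $R_X$ be the left invariant vector field of $X$. The connection is $\nabla_X=R_X-i\ell f(X)+s(\Lambda_X)$ for $X\in\fr m$, where $2\langle\Lambda_{e_a}e_b,e_c\rangle=c_{ab}^c+c_{ca}^b+c_{cb}^a$. Separating the terms with a repeated index gives
\[
-i\sum_a\gamma(e_a)s(\Lambda_{e_a})=\kappa+\frac i2\sum_a\tr(\ad e_a)\gamma(e_a).
\]
With respect to left Haar measure, $d\rho(X)=R_X-\frac12\tr\ad X$. Thus $D(\rho)=-i\eps\sum_a\gamma(e_a)\nabla_{e_a}$. This operator is essentially self-adjoint because $G/K$ is complete \cite{Ch}. The last two assertions pass to multiples and to subrepresentations.
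\end{proof}

We use the same symbol for an operator and its closure. We say that a self-adjoint operator has \emph{gap} $c$ if its spectrum meets $(-c,c)$ at most in $0$. We say that its kernel is \emph{chiral} if $\Gamma$ acts on it by a scalar.

\begin{definition}
A family of odd self-adjoint operators $D(\rho)$ on $(\cH_\rho\otimes W)^K$ \emph{realizes} $\pi\in\widehat G_\chi$ \emph{with gap} $c$ if, for every $\rho\in\cR(G,\chi)$, the operator $D(\rho)$ has gap $c$ and a chiral kernel of dimension $[\rho:\pi]$.
\end{definition}

\begin{lemma}\label{left}
If the operators \eqref{dirac} for $W=\overline{S\otimes\tau}$ realize $\pi$, then $\cH(\ell f,\tau)\simeq\pi$.
\end{lemma}
\begin{proof}
The $\pi$-isotypic part of the right regular representation is $\bar\pi\otimes\pi$ under left and right translations \cite{DM}. The kernel lies in this part and equals $\overline{\cH_\pi}\otimes\ker D(\pi)$, where $\ker D(\pi)$ is a line. Now take complex conjugates.
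\end{proof}

\subsection{Comparison of kernels}
Put $\|\psi\|_D^2=\|D\psi\|^2+\|\psi\|^2$.

\begin{lemma}\label{compare}
For all $C,c>0$ there is $\delta>0$ with the following property. Let $D,D'$ be odd self-adjoint operators on graded Hilbert spaces $\cH,\cH'$. Let $J:\cH'\to\cH$ be a graded isometry which maps a core of $D'$ into the domain of $D$, and put $R=DJ-JD'$. Suppose that, for $\psi'$ in this core and $\psi$ in a core of $D$,
\begin{gather}
\|R\psi'\|\le C\|\psi'\|_{D'},\qquad\|J^*R\psi'\|\le\delta\|\psi'\|_{D'},\label{c1}\\
\|(1-JJ^*)\psi\|\le\delta\|\psi\|_D.\label{c2}
\end{gather}
If $D'$ has gap $c$ and a chiral kernel, then $D$ has gap $c/2$ and a chiral kernel of the same dimension.
\end{lemma}
\begin{proof}
For $u=(D-i)\psi$ and $u'=(D'+i)\psi'$, we have
\[
\langle J^*(D-i)^{-1}u-(D'-i)^{-1}J^*u,\,u'\rangle=-\langle\psi,R\psi'\rangle.
\]
Writing $\psi=JJ^*\psi+(1-JJ^*)\psi$, we bound the right side by $(1+C)\delta\|u\|\|u'\|$. Together with \eqref{c2}, this gives
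\[
\|(D-i)^{-1}-J(D'-i)^{-1}J^*\|\le(2+C)\delta.
\]
The same bound holds for the difference of the imaginary parts, which are $T=(1+D^2)^{-1}$ and $T'=J(1+D'^2)^{-1}J^*$.

The spectrum of $T'$ lies in $[0,(1+c^2)^{-1}]\cup\{1\}$. For small $\delta$, the spectrum of $T$ therefore lies in the union of $[0,(1+c^2/4)^{-1}]$ and a small neighborhood of $1$. Moreover, the Riesz projections $\Pi,\Pi'$ of $T,T'$ for this neighborhood satisfy $\|\Pi-\Pi'\|<1$. Both commute with the grading, so their ranks agree in each chirality. The range of $\Pi'$ is $J\ker D'$. Hence the range of $\Pi$ is chiral. The odd operator $D$ preserves this range, so it vanishes there.
\end{proof}

\subsection{A Weitzenb\"ock estimate}
Suppose that the orthonormal basis is written as $e_1,\dots,e_r,x_1,y_1,\dots,x_m,y_m$. Let $\fr m'$ be the span of the $e_a$, and let $\fr v$ be the span of the $x_j,y_j$. Put
\[
a_j=p(y_j)+ip(x_j),\qquad\iota_j=i\gamma(x_j)\gamma(y_j),\qquad P=\prod_j\frac{1+\iota_j}2.
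\]
The $\iota_j$ are commuting Hermitian involutions. The space $PW$ is stable under $\gamma(\fr m')$, and $\Gamma$ restricts on it to a chirality involution for $\fr m'$. Since $\gamma(x_j)P=i\gamma(y_j)P$, we have
\begin{equation}\label{vac}
\sum_j\bigl(p(x_j)\gamma(x_j)+p(y_j)\gamma(y_j)\bigr)P=\sum_ja_j\gamma(y_j)P.
\end{equation}
A Clifford monomial containing exactly one of $\gamma(x_j),\gamma(y_j)$ anticommutes with $\iota_j$, so its compression by $P$ is zero. In particular, for $\alpha\in\mathrm{End}(\fr v)$,
\begin{equation}\label{theta}
Ps(\alpha)P=i\theta(\alpha)P,\qquad\theta(\alpha)=\frac14\sum_j\bigl(\langle\alpha x_j,y_j\rangle-\langle\alpha y_j,x_j\rangle\bigr).
\end{equation}

\begin{remark}\label{clifford}
Suppose that $K$ preserves $\fr m'$, $\fr v$ and the complex structure $x_j\mapsto y_j$. Let $\fr v^+$ be the complex span of the $x_j+iy_j$. Clifford multiplication gives an isomorphism $\bigwedge\fr v^+\otimes PW\simeq W$. Hence $W\mapsto PW$ is an equivalence from $K$-equivariant Clifford modules over $\fr m$ to those over $\fr m'$.
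\end{remark}

Let $N(\psi)^2$ be the sum of $\|p(X)\psi\|^2$ over all basis vectors $X$.

\begin{lemma}\label{weitz}
Suppose that $|[X,Y]_{\fr m}|\le M$ and $\|\ad([X,Y]_{\fr k})|_{\fr m}\|\le M$ for all basis vectors $X,Y$. Suppose that $0<b\le\omega(x_j,y_j)\le b'$, and that $|\omega|\le\mu$ on all other unordered pairs of basis vectors. Then, with $C$ depending only on $M$ and $\dim\fr m$, every smooth $\psi\in(\cH_\rho\otimes W)^K$ satisfies
\begin{gather}
N(\psi)^2\le C(1+b'+\mu)\|\psi\|_D^2,\label{w1}\\
\begin{split}
\sum_j\|a_j\psi\|^2&+2b\|(1-P)\psi\|^2\\
&\le\|D\psi\|^2+C\eps\bigl(N(\psi)+\|\psi\|\bigr)\|\psi\|+C\mu\|\psi\|^2.
\end{split}\label{w2}
\end{gather}
\end{lemma}
\begin{proof}
Summing over the ordered basis, we have
\[
(D-\eps\kappa)^2=\sum_Xp(X)^2+\sum_{X<Y}[p(X),p(Y)]\gamma(X)\gamma(Y).
\]
By \eqref{kinv}, $\|p([X,Y])\psi\|\le C(N(\psi)+\|\psi\|)$. Also $\|\kappa\|\le C$. Put $b_j=\omega(x_j,y_j)$. By \eqref{comm}, the quantity $\|D\psi\|^2$ differs from $N(\psi)^2-\sum_jb_j\langle\iota_j\psi,\psi\rangle$ by at most the last two terms of \eqref{w2}. This gives \eqref{w1}. For \eqref{w2}, use
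\[
p(x_j)^2+p(y_j)^2-b_j\iota_j=a_j^*a_j+b_j(1-\iota_j)+\eps\,p([x_j,y_j])
\]
and $\sum_j(1-\iota_j)\ge2(1-P)$.
\end{proof}

\begin{corollary}\label{large}
Fix $f$, two invariant metrics and $C_0>0$. There are $\ell_0,c>0$ with the following property. Let $W$ have level $\ell\ge\ell_0$, and let $\beta$ be an odd $K$-invariant Hermitian operator on $W$ with $\|\beta\|\le C_0$. Then, for either metric, $D(\rho)+\eps\beta$ has gap $c$ and a chiral kernel. The dimension of this kernel is the same for both metrics and is independent of $\beta$. If the basis is chosen with $r=0$ and $\mu=0$, then $P$ is injective on the kernel.
\end{corollary}
\begin{proof}
Consider the segment joining the two inner products. Each of its points has an orthonormal basis with $r=0$ and $\mu=0$, and $M,b,b'$ can be chosen uniformly. Put $\tilde D=D+\eps\beta$. Lemma \ref{weitz} gives
\[
\|(1-P)\psi\|^2\le C\bigl(\|\tilde D\psi\|^2+\eps\|\psi\|^2\bigr).
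\]
Take $\ell_0$ so large that $C\eps\le1/2$. Then $P$ is injective on the kernel. Since $PW$ is chiral, $\tilde D$ is uniformly bounded below on the opposite chirality. The nonzero spectra of $\tilde D^2$ on the two chiralities coincide, so we obtain the gap.

Write the inner products on the segment as $\langle\alpha_s\,\cdot,\cdot\rangle$. Use the bases $\alpha_s^{-1/2}e_a$ and the Clifford actions $\gamma\circ\alpha_s^{1/2}$, and let $\beta$ vary linearly in $s$. By \eqref{w1},
\begin{equation}\label{lip}
\|(\tilde D_s-\tilde D_{s'})\psi\|\le C|s-s'|\,\|\psi\|_{\tilde D_{s'}}.
\end{equation}
Lemma \ref{compare} with $J=1$ shows that $\dim\ker\tilde D_s$ is locally constant.
\end{proof}

\section{Normal subgroups and coadjoint orbits}\label{sec:normal}
\begin{lemma}\label{tri}
Let $(G,Z)$ be a pair with $\fr g/\fr z$ not semisimple. There is a canonical closed normal subgroup $A\supset Z$ such that $A/Z$ is connected, abelian and nontrivial, and one of the following holds:
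\begin{enumerate}
\item[(a)] $\fr a$ is abelian;
\item[(h)] $\fr a$ is a Heisenberg algebra with center $\fr z$, and $A/Z$ is a vector group.
\end{enumerate}
Let $A_c/Z$ be the maximal torus of $A/Z$. The Lie algebra $\fr c$ of $A_c$ is central in $\fr g$.
\end{lemma}
\begin{proof}
Let $A_1/Z$ be the identity component of the center of the nilradical of $G/Z$. It is closed, normal and nontrivial. Its maximal torus is normal, hence centralized by $(G/Z)^0$. This torus acts trivially on $\fr z$ and on $\fr g/\fr z$. Being compact, it acts trivially on $\fr g$.

If the center of $\fr a_1$ is $\fr z$, take $A=A_1$; then (h) holds. Otherwise let $A/Z$ be the identity component of the kernel of the action of $A_1/Z$ on $\fr a_1$. Then $\fr a$ is the center of $\fr a_1$, and (a) holds.
\end{proof}

We regard the zero Lie algebra as semisimple. The next lemma allows us to use Mackey's theory without any regularity assumption on orbit spaces.

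\begin{lemma}\label{trans}
Assume that $Z$ is a circle. Let $A\supset Z$ be a closed normal subgroup which is unimodular and of type I, and let $\pi\in\widehat G_\chi$. Then the spectral measure of $\pi|_A$ is carried by one $G$-orbit in $\widehat A$.
\end{lemma}
\begin{proof}
The two-sided regular representation of $G\times G$ contains $\bar\pi\otimes\pi$. Its restriction to $A\times A$ is the direct integral of the spaces $L^2(gA)$ over $G/A$. By the Plancherel theorem for $A$, the spectral measure of $L^2(gA)$ is carried by the pairs $(\overline{g\sigma},\sigma)$ with $\sigma\in\widehat A$. Hence, if $\mu$ is the spectral measure of $\pi|_A$, then $\mu\times\mu$ is carried by the orbit equivalence relation. Now apply Fubini's theorem.
\end{proof}

\subsection{The abelian case}\label{sec:ab}
Assume (a), and put $m=\dim\fr a/\fr c$. Let $\Xi_\chi$ be the set of unitary characters of $A$ which extend $\chi$. Such a character $\chi'$ is determined by its differential $i\ell\xi$, where $\xi\in\fr a^*$. The component of $\Xi_\chi$ containing it is identified with $\xi+\fr c^\perp$.

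Suppose that the $G$-orbit of $\chi'$ is open in $\Xi_\chi$. Put
\[
H=G(\xi),\qquad A_0=\exp(\ker\xi)=(\ker\chi')^0,\qquad G'=H/A_0,\qquad Z'=A/A_0.
\]
Then $(G',Z')$ is a pair which depends only on $\xi$, the character $\chi'$ has level $\ell$, and $\dim G'<\dim G$.

\begin{proposition}\label{abrep}
Every $\rho\in\cR(G,\chi)$ has the form $\Ind_H^G\sigma\oplus\rho_1$, where $\sigma\in\cR(G',\chi')$ and the spectral measure of $\rho_1|_A$ vanishes on the orbit of $\chi'$. We have $[\rho:\Ind_H^G\pi']=[\sigma:\pi']$. Induction identifies the disjoint union of the sets $\widehat{G'}_{\chi'}$, taken over the open orbits in $\Xi_\chi$, with $\widehat G_\chi$.
\end{proposition}
\begin{proof}
By the imprimitivity theorem \cite{Ma}, induction is an equivalence from the representations of $H$ on which $A$ acts by $\chi'$ to the representations of $G$ whose spectral measure is carried by the orbit of $\chi'$. We have
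\[
\Ind_Z^G\chi=\int^\oplus_{\Xi_\chi}\Ind_A^G\chi''\,d\chi''.
\]
The part carried by the open orbit is a nonzero multiple of $\Ind_A^G\chi'=\Ind_H^G\Ind_{Z'}^{G'}\chi'$. This proves everything except exhaustion.

Let $\pi\in\widehat G_\chi$. The spectral measure of $\pi|_A$ is absolutely continuous, and by Lemma \ref{trans} it is carried by one orbit. This orbit has positive measure, so it is open.
\end{proof}

\begin{proposition}\label{aborb}
If $f$ is elliptic and $X(f,\chi)\ne\emptyset$, then $f|_{\fr a}$ corresponds to a character in $\Xi_\chi$ with open orbit. Fix such a character $\chi'$, with $\xi$ as above. Then $f\mapsto f'=f|_{\fr h}$, for $f$ extending $\xi$, induces a bijection from the $G$-orbits of these forms to the coadjoint orbits of $G'$ with $f'(Z_0)=1$. The form $f$ is elliptic, or regular elliptic, exactly when $f'$ is. For elliptic $f$ there is a bijection $W\mapsto W'$ from $X(f,\chi)$ to $X(f',\chi')$.
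\end{proposition}
\begin{proof}
For any $f$, with $\fr k=\fr g(f)$, the stabilizer $\fr h$ of $f|_{\fr a}$ is the $\omega$-orthogonal of $\fr a$. Thus $\omega$ pairs $\fr g/\fr h$ perfectly with $\fr a/(\fr a\cap\fr k)$. The orbit of $f|_{\fr a}$ has dimension $m$ exactly when $\fr a\cap\fr k=\fr c$, and this holds if $f$ is elliptic. The group $A_c$ acts on a spinor module by a character. The inverse of this character extends $\chi$ and has differential $i\ell f|_{\fr c}$. Since $A/A_c$ is a vector group, the first assertion follows.

Now let $f$ extend $\xi$. For $Y\in\fr a$ we have $\Ad^*(\exp Y)f=f+\omega(\cdot,Y)$, and these forms fill $f+\fr h^\perp$. This gives the bijection of orbits. It also gives $H(f')=KA$ and $K\cap A=A_c$. With $K'=G'(f')$, we obtain $K'/Z'\simeq K/A_c$. The group $A_c/Z$ is a torus with central Lie algebra, and a compact nilpotent Lie algebra is abelian. The assertions on ellipticity follow.

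Let $f$ be elliptic. Inside $\ker f$ choose a $K$-invariant complement $\fr y$ of $\fr c$ in $\fr a$, a $K$-invariant complement $\fr m'$ of $\fr k+\fr a$ in $\fr h$, and then $\fr m\supset\fr m'\oplus\fr y$. The form $\omega$ is nondegenerate on $\fr m'\simeq\fr g'/\fr k'$. Its $\omega$-orthogonal $\fr v$ in $\fr m$ contains $\fr y$ as a Lagrangian subspace. Choose a $K$-invariant Lagrangian complement $\fr x$. Let $(y_j)$ be orthonormal for a $K$-invariant inner product on $\fr y$, and define $x_j\in\fr x$ by $\omega(x_j,y_l)=\delta_{jl}$. Then $K$ acts on $\fr x$ and $\fr y$ by the same orthogonal matrices.

Use a metric for which the $x_j,y_j$ are orthonormal and orthogonal to $\fr m'$. Put $W'=PW$, and let $A$ act on it by $\chi'^{-1}$. For $X\in\fr k$ we have $\theta(\ad X|_{\fr v})=0$. By \eqref{theta} and Remark \ref{clifford}, the map $W\mapsto W'$ is the required bijection.
\end{proof}

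\subsection{The Heisenberg case}\label{sec:heis}
Assume (h). The group $A/Z$ acts simply transitively on $\{\xi\in\fr a^*;\xi(Z_0)=1\}$. Fix such a $\xi$, and put $H=G(\xi)$ and $\fr v=\ker\xi$. Then $G=HA$, $H\cap A=Z$ and $\fr g=\fr h\oplus\fr v$. The group $H$ acts symplectically on $\fr v$. Let $G'$ be the double cover of $H$ pulled back from the metaplectic group of $\fr v$. Put $Z'=Z\times\{\pm1\}$ and $\chi'=\chi\times\mathrm{sgn}$. Again $(G',Z')$ is a pair, and $\dim G'<\dim G$.

Let $f$ extend $\xi$, and let $(x_j,y_j)$ be a symplectic basis of $\fr v$. The irreducible representation of $A$ with character $\chi$ acts on $L^2(\R^m)$ by $p(x_j)=-i\partial_j$ and $p(y_j)=u_j$. Together with the metaplectic representation, it defines a representation $\varpi$ of $G'\ltimes A$. An element $\alpha\in\fr{sp}(\fr v)$ acts by
\[
d\varpi(\alpha)=\frac i2\sum_j\bigl(p(\alpha y_j)p(x_j)-p(\alpha x_j)p(y_j)\bigr).
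\]
Let $\phi$ be the Gaussian $e^{-|u|^2/2}$, normalized in $L^2$. If the basis is declared orthonormal, then $\mathrm{Re}\langle p(v)p(w)\phi,\phi\rangle=\frac12\langle v,w\rangle$. Hence
\begin{equation}\label{berry}
\langle d\varpi(\alpha)\phi,\phi\rangle=-i\theta(\alpha).
\end{equation}

\begin{proposition}\label{heis}
The map $\sigma\mapsto\sigma\otimes\varpi$ is an equivalence from $\cR(G',\chi')$ to $\cR(G,\chi)$. The map $f\mapsto f'=f|_{\fr h}$, for $f$ extending $\xi$, induces a bijection between the coadjoint orbits of $G$ and of $G'$ with value $1$ at $Z_0$. The form $f$ is elliptic, or regular elliptic, exactly when $f'$ is. For elliptic $f$ there is a bijection $W\mapsto W'$ from $X(f,\chi)$ to $X(f',\chi')$.
\end{proposition}
\begin{proof}
By the Stone--von Neumann theorem, $\sigma\mapsto\sigma\otimes\varpi$ is an equivalence from the representations of $G'$ with character $\chi'$ to those of $G$ with character $\chi$. It sends $\Ind_{Z'}^{G'}\chi'$ to $\Ind_A^G(\varpi|_A)$, and $\Ind_Z^G\chi$ is a multiple of the latter. This proves the first assertion. The assertions on orbits follow because $f$ vanishes on $\fr v$, so that $K=H(f')$.

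Let $f$ be elliptic. Choose a $K$-invariant complement $\fr m'\subset\ker f$ of $\fr k$ in $\fr h$, and put $\fr m=\fr m'\oplus\fr v$. Choose the symplectic basis so that $K$ preserves the complex structure $x_j\mapsto y_j$. Use a metric for which this basis is orthonormal and orthogonal to $\fr m'$. The double cover $K'=G'(f')$ of $K$ acts on $\mathbb C\phi$ by a character which is nontrivial on $-1$. Put $W'=\mathbb C\phi\otimes PW$. In the action of $\fr k$ on $W'$, the scalars \eqref{theta} and \eqref{berry} cancel. By Remark \ref{clifford} we obtain the required bijection.
\end{proof}

\subsection{The semisimple case}\label{sec:ss}
Assume that $\fr g/\fr z$ is semisimple and that $Z$ is a circle. If the center of $G^0$ is not compact, then there are no elliptic forms and $\widehat{G^0}_\chi$ is empty. Otherwise, let $\fr g=\fr u\oplus\fr p$ be a Cartan decomposition, where $U\supset Z$ is a maximal compact subgroup of $G^0$. Give $\fr p$ the Killing metric. Let $\widetilde U$ be the spin cover of $U$ for $\fr p$, and put $D_{\fr p}=-i\eps\sum d\rho(e)\gamma(e)$, summed over an orthonormal basis of $\fr p$. We use the following known result.

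\begin{theorem}[\cite{HC}, \cite{Pa}, {\cite[Theorem 9.3]{AS}}]\label{known}
The set $\widehat{G^0}_\chi$ is parametrized by the $G^0$-orbits of the forms $\lambda$ such that $\lambda(Z_0)=\ell$, the stabilizer $G^0(\lambda)$ is a compact Cartan subgroup, and $\lambda$ minus the half sum of the positive roots is analytically integral. The parametrization $\lambda\mapsto\pi_\lambda$ is compatible with automorphisms. Suppose that $G^0(\lambda)\subset U$, and let $E_\lambda$ be the irreducible $\widetilde U$-module with infinitesimal character $\lambda$. Then, for $\rho\in\cR(G^0,\chi)$, the kernel of $D_{\fr p}$ on $\Hom_{\widetilde U}(E_\lambda,\cH_\rho\otimes S_{\fr p})$ is chiral and has dimension $[\rho:\pi_\lambda]$.
\end{theorem}

For the case in which the commutator subgroup of $G^0$ has infinite center, see \cite{W1,W2,CHW}. The next fact is also well known, at least for finite center.

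\begin{lemma}\label{gap}
The operator in Theorem \ref{known} has a gap which is independent of $\rho$.
\end{lemma}
\begin{proof}
By the Plancherel theorem \cite{HW}, it suffices to consider representations induced from cuspidal parabolic subgroups, with a discrete series parameter $\lambda'$ and a unitary continuous parameter $\nu$. Parthasarathy's formula \cite{Pa} gives
\[
D_{\fr p}^2=\eps^2(|\lambda|^2-|\lambda'|^2+|\nu|^2).
\]
The space on which this operator acts does not depend on $\nu$. Suppose that it is nonzero. Taking $\nu=0$, we get $|\lambda'|\le|\lambda|$.

If equality holds, then $E_\lambda$ occurs in the Dirac cohomology at $\nu=0$. By the theorem of Huang and Pand\v zi\'c \cite{HP}, the infinitesimal character $\lambda'$ is then conjugate to $\lambda$, so it is regular. This is impossible for a proper parabolic subgroup, because the corresponding Cartan subalgebra has a real root, which is orthogonal to $\lambda'$. Finally, $\lambda'$ runs through a discrete set, so the positive values of $|\lambda|^2-|\lambda'|^2$ are bounded away from $0$.
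\end{proof}

Let $f$ be elliptic with $X(f,\chi)\ne\emptyset$. The group $K\cap G^0$ is the centralizer of an elliptic element, so it is connected and equals $K^0$. It contains the center of $G^0$ and a compact Cartan subgroup $T$. Choose the Cartan decomposition to be $K$-stable, with $\fr k\subset\fr u$. Let $\fr q$ be the $T$-invariant complement of $\fr k$ in $\fr u$, and put $\fr m=\fr q\oplus\fr p$.

Give $\fr q$ the K\"ahler metric of the flag manifold $U\cdot f$. For $t\ge1$, rescale it so that an orthonormal basis $(e)$ of $\fr q$ is replaced by $(te)$. Since $[\fr u,\fr p]\subset\fr p$ and $[\fr p,\fr p]\subset\fr u$, formula \eqref{dirac} becomes
\begin{equation}\label{split}
\begin{gathered}
D=tD_{\fr q}+D_{\fr p}+\eps t^{-1}\beta,\\
D_{\fr q}=\sum_e\bigl(p(e)-i\eps\,s(\ad e|_{\fr p})\bigr)\gamma(e)+\eps\kappa_{\fr q}.
\end{gathered}
\end{equation}
Here $\kappa_{\fr q}$ is the cubic term of $U/K^0$, and $\beta$ is a fixed $K$-invariant cubic element, coming from $[\fr p,\fr p]_{\fr q}$.

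Let $\delta_{\fr k}$ be a half sum of positive roots of $\fr k$, and put $\lambda=\ell f+\delta_{\fr k}$. We assume that either $f$ is regular or $\ell$ is large. Then $\lambda$ is a parameter as in Theorem \ref{known}.

\begin{proposition}\label{ss}
For $W\in X(f,\chi)$ there is $\pi_{f,W}\in\widehat G_\chi$ which is realized by $tD_{\fr q}+D_{\fr p}$ for all $t\ge1$, with a gap depending only on $G^0$ and $\ell f$. The map $(f,W)\mapsto\pi_{f,W}$ is a bijection from the conjugacy classes of pairs with $f$ regular onto $\widehat G_\chi$.
\end{proposition}
\begin{proof}
Let $V(\rho)$ be the subspace of $\cH_\rho\otimes\overline S$ on which $\fr k$ acts by $i\ell f$. For $W=\overline{S\otimes\tau}$ we have $(\cH_\rho\otimes W)^K=\Hom_{\widetilde K}(\tau,V(\rho))$, where $\widetilde K=\widetilde G(f)$.

The operator $D_{\fr q}$ on $V(\rho)$ is the Dirac operator of $U/K^0$ applied to the $\widetilde U$-module $\cH_\rho\otimes S_{\fr p}$. It has a gap because $U/K^0$ is compact. The Dirac operator of this K\"ahler manifold is the Dolbeault operator of the line bundle with weight $\ell f-\delta_{\fr q}$, where $\delta_{\fr q}$ is the half sum of the compact roots which are positive on $f$. This weight is dominant. By the Borel--Weil--Bott theorem, $\ker D_{\fr q}$ is $\Hom_{\widetilde U}(E_\lambda,\cH_\rho\otimes S_{\fr p})$ tensored with a chiral line.

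The operator $D_{\fr p}$ commutes with $\widetilde U$ and anticommutes with $\gamma(\fr q)$. Hence $(tD_{\fr q}+D_{\fr p})^2=t^2D_{\fr q}^2+D_{\fr p}^2$. By Theorem \ref{known} and Lemma \ref{gap}, the operator $tD_{\fr q}+D_{\fr p}$ on $V(\rho)$ has the asserted gap. Its kernel $E(\rho)$ is chiral, is independent of $t$, and has dimension $[\rho|_{G^0}:\pi_\lambda]$.

The stabilizer of $\pi_\lambda$ in $G$ is $G_1=KG^0$. This is clear for regular $f$. In general, $K$ preserves the $G^0$-orbit of $\lambda$. Conversely, an element $g$ fixing $\lambda$ normalizes $\fr t$ and satisfies $\ell(gf-f)=\delta_{\fr k}-g\delta_{\fr k}$. The normalizer acts on $\fr t^*$ through a finite group, so $gf=f$ when $\ell$ is large.

Extend $\pi_\lambda$ to a projective representation of $G_1$. The representations of $G_1$ which restrict to multiples of $\pi_\lambda$ are the $\pi_\lambda\otimes\mu$, where $\mu$ is a projective representation of $G_1/G^0=K/K^0$ with a fixed cocycle. We have $E(\pi_\lambda\otimes\mu)=E(\pi_\lambda)\otimes\mu$, and $E(\pi_\lambda)$ is a line. Therefore $E$ is an equivalence from these representations to the representations of $\widetilde K$ with differential $i\ell f$ in which $-1$ acts by $-\mathrm{id}$.

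Let $\pi_1$ correspond to $\tau$, and put $\pi_{f,W}=\Ind_{G_1}^G\pi_1$. By Mackey's theory it is irreducible, and $[\rho:\pi_{f,W}]=[E(\rho):\tau]$. It is contained in $\Ind_{G^0}^G\pi_\lambda$, so it lies in $\widehat G_\chi$. This proves the first assertion, and also injectivity for regular $f$.

Let $\pi\in\widehat G_\chi$. By Lemma \ref{trans} applied to $G^0$, the spectral measure of $\pi|_{G^0}$ is carried by a countable orbit. Hence $\pi=\Ind_{G_1}^G(\pi_\lambda\otimes\mu)$, where $\pi_\lambda\in\widehat{G^0}_\chi$, the group $G_1=G(\lambda)G^0$ is its stabilizer, and $\mu$ is irreducible. Since $\pi_\lambda\otimes\mu\subset\pi|_{G_1}$ belongs to $\cR(G_1,\chi)$, the representation $\mu$ occurs in a twisted regular representation of the discrete group $G_1/G^0$. The twisted group von Neumann algebra is finite, so $\mu$ is finite-dimensional. Its Hilbert--Schmidt norm is then a constant and square-summable function on $G_1/G^0$. Thus $G_1/G^0$ is finite, $f=\lambda/\ell$ is regular elliptic, and $\pi$ is one of the $\pi_{f,W}$.
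\end{proof}

\subsection{Unitary equivalences}
Let $(G,Z)$ be any pair, let $f$ be regular elliptic, and let $W\in X(f,\chi)$. We define $\pi_{f,W}$ by induction on $\dim G$. In the semisimple case we use Proposition \ref{ss}. Otherwise we take $\xi=f|_{\fr a}$ and put
\begin{equation}\label{rec}
\pi_{f,W}=\begin{cases}\Ind_H^G\pi_{f',W'}&\text{in case (a)},\\ \pi_{f',W'}\otimes\varpi&\text{in case (h)}.\end{cases}
\end{equation}
For an elliptic $f$ which is not regular, the same recursion defines $\pi_{f,W}\in\widehat G_\chi$ at all sufficiently large levels.

The auxiliary complements, inner products and complex structures range over connected families, and representations of the compact group $K'/\ker\chi'$ are rigid. Hence the class of $W'$ does not depend on these choices. Neither does $\pi_{f,W}$. By induction, Propositions \ref{abrep}, \ref{aborb}, \ref{heis} and \ref{ss} give the following theorem.

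\begin{theorem}\label{param}
The map $(f,W)\mapsto\pi_{f,W}$ is a bijection from the $G$-conjugacy classes of pairs with $f$ regular elliptic and $W\in X(f,\chi)$ onto $\widehat G_\chi$.
\end{theorem}

\section{Existence of realizations}\label{sec:exist}
\subsection{Degeneration of the metric}
Let $f$ be elliptic, and assume that we are in case (a) or (h). We keep the notation of Sections \ref{sec:ab} and \ref{sec:heis}. Fix an invariant metric on $\fr m'$, with orthonormal basis $(e_a)$. For $t\ge1$, define a $K$-invariant metric on $\fr m$ by declaring the following basis orthonormal:
\begin{equation}\label{frame}
(e_a,\ t^{-1}x_j,\ t^3y_j)\ \text{ in case (a)},\qquad(e_a,\ tx_j,\ ty_j)\ \text{ in case (h)}.
\end{equation}
The rescaled vectors act on $W$ by the same Clifford operators for all $t$, so $P$ does not depend on $t$. Let $D_t$ be the resulting operator \eqref{dirac}, with cubic term $\kappa_t$. Let $D',\kappa',p'$ be the corresponding objects for $(G',f',W')$.

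\begin{proposition}\label{step}
For every $c>0$ there is $t_0$, independent of $\ell$, $\chi$ and $W$, with the following property. If $D'$ realizes $\pi'$ with gap $c$ and $t\ge t_0$, then $D_t$ realizes $\Ind_H^G\pi'$ in case \textup{(a)}, and $\pi'\otimes\varpi$ in case \textup{(h)}, with gap $c/2$.
\end{proposition}
\begin{proof}
Let $\rho\in\cR(G,\chi)$, and let $\sigma$ be given by Proposition \ref{abrep} or \ref{heis}. By Lemma \ref{compare}, it suffices to construct graded isometries
\[
J:(\cH_\sigma\otimes W')^{K'}\longrightarrow(\cH_\rho\otimes W)^K
\]
satisfying \eqref{c1} and \eqref{c2} with $C$ fixed and $\delta=O(t^{-1/2})$. All constants below are independent of $t,\ell,\chi,W$ and $\rho$.

\emph{Step 1: a priori bounds.} The constant $M$ of Lemma \ref{weitz} for the basis \eqref{frame} is bounded in $t$. In case (h) this follows from $[\fr m',\fr m']\subset\fr h$, $[\fr m',\fr v]\subset\fr v$ and $[\fr v,\fr v]\subset\fr z$.

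In case (a), give $\fr m',\fr x,\fr y$ the weights $0,-1,3$. The structure constant $c_{ab}^c$ is multiplied by $t^{w_a+w_b-w_c}$. We have $[\fr y,\fr y]=0$, $[\fr g,\fr y]\subset\fr c\oplus\fr y$ and $[\fr m',\fr m']\subset\fr h$, so no positive power occurs. The $\fr k$-component of a bracket involving $\fr y$ is central, and the other $\fr k$-components are bounded.

We apply Lemma \ref{weitz} with $b=b'=t^2$ and $\mu$ fixed. For smooth $\psi$ with $\|\psi\|_{D_t}=1$, we get
\begin{equation}\label{apriori}
N(\psi)\le Ct,\qquad\|t^{-1}a_j\psi\|+\|(1-P)\psi\|\le Ct^{-1/2}.
\end{equation}
Here $N$ and $a_j$ refer to the basis \eqref{frame}. We also use the spectral gap of the harmonic oscillator. For a function $\Psi$ on $\R^m$ with values in a Hilbert space, it says that
\begin{equation}\label{osc}
\Bigl\|\Psi-\phi\otimes\int\phi\Psi\,du\Bigr\|^2\le\frac12\sum_j\|(\partial_j+u_j)\Psi\|^2.
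\end{equation}

\emph{Step 2: case \textup{(h)}.} Here $\cH_\rho=\cH_\sigma\otimes L^2(\R^m)$ and $W'=\mathbb C\phi\otimes PW$. Let $J$ be the inclusion. Since $t^{-1}a_j=\partial_j+u_j$, the estimates \eqref{apriori} and \eqref{osc} give \eqref{c2}.

Put $\alpha_a=\ad e_a|_{\fr v}$. Then $\kappa_t=\kappa'-i\sum_a\gamma(e_a)s(\alpha_a)$ and $p(e_a)=p'(e_a)-i\eps\,d\varpi(\alpha_a)$. By \eqref{vac},
\[
D_tJ-JD'=-i\eps\sum_a\gamma(e_a)\bigl(d\varpi(\alpha_a)+s(\alpha_a)\bigr)J.
\]
This operator is uniformly bounded. By \eqref{theta} and \eqref{berry}, it is annihilated by $J^*$. Thus \eqref{c1} holds.

\emph{Step 3: coordinates in case \textup{(a)}.} Realize $\Ind_H^G\sigma$ by right translations on functions $\Phi:G\to\cH_\sigma$ which transform on the left by $\sigma$ times the usual positive character. Smooth vectors are smooth functions \cite{Po}. The spectral projections of $A$ are the multiplications by indicator functions on $H\backslash G$.

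We use the chart $v\mapsto H\exp v$ on a fixed small ball in $\fr x$. The point $v=\sum v_jx_j$ corresponds to $\xi_v=\xi\circ\Ad(\exp v)$, and
\begin{equation}\label{xiv}
\xi_v(y_j)=v_j+O(|v|^2).
\end{equation}
On the chart, the squared norm is $\int\|\Phi(\exp v)\|^2w(v)\,dv$, with $w$ smooth, positive and $K$-invariant. Substitute
\[
v=\eps t^{-2}u,\qquad\Psi(u)=(\eps t^{-2})^{m/2}w(v)^{1/2}\Phi(\exp v).
\]
For large $t$ the chart contains the ball $|u|\le t$. The norm becomes the $L^2$ norm in $u$, and $k\in K$ sends $\Psi(u)$ to $\sigma(k)\Psi(\Ad(k)^{-1}u)$.

For $X\in\fr m$, define $\eta_X(v)\in\fr h$ and $V_X(v)\in\fr x$ by
\[
e^{\ad v}X=\eta_X(v)+\frac{e^{\ad v}-1}{\ad v}\,V_X(v).
\]
Put $L_X=V_X\cdot\partial_v+\frac12\operatorname{div}_vV_X$. Differentiating the action gives
\begin{equation}\label{local}
p(X)=-i\eps L_X+p'(\eta_X(v))+\eps^{-1}f(\eta_X(v)).
\end{equation}
Indeed, the real scalar term in $d\rho(X)$ must be $\frac12\operatorname{div}_vV_X$, by skew-symmetry. Taylor expansion gives
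\[
\begin{array}{ll}
V_{y_j}=0,&\eta_{y_j}=e^{\ad v}y_j\in\fr a,\\[2pt]
V_{x_j}=x_j+O(|v|),\quad&\eta_{x_j}=\frac12[v,x_j]_{\fr h}+O(|v|^2),\\[2pt]
V_{e_a}=O(|v|),&\eta_{e_a}=e_a+[v,e_a]_{\fr h}+O(|v|^2),
\end{array}
\]
where the projection to $\fr h$ is along $\fr x$. We have $p'(\fr a)=0$. Since $\fr m\subset\ker f$ and $\omega(\fr x,\fr x+\fr m')=0$, both $f(\eta_{x_j})$ and $f(\eta_{e_a})$ are $O(|v|^2)$.

\emph{Step 4: proof of \eqref{c1} in case \textup{(a)}.} Let $\zeta$ be a smooth radial function with values in $[0,1]$, equal to $1$ for $|u|\le1/2$ and supported in $|u|<1$. Put $\zeta_t(u)=\zeta(u/t)$ and $\phi_t=\zeta_t\phi/\|\zeta_t\phi\|$. Define $J\psi'=\phi_t\otimes\psi'$.

Let $\psi'$ be smooth with $\|\psi'\|_{D'}=1$. By \eqref{kinv} and \eqref{w1} for $G'$, we have $\|p'(X)\psi'\|\le C|X|$ for $X\in\fr h$. From \eqref{xiv} and \eqref{local} we obtain, with errors measured in norm,
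\begin{align*}
p(t^3y_j)J\psi'&=t\,u_j\phi_t\otimes\psi'+O(t^{-1}),\\
p(t^{-1}x_j)J\psi'&=-it\,\partial_j\phi_t\otimes\psi'+O(t^{-1}),\\
p(e_a)J\psi'&=\phi_t\otimes p'(e_a)\psi'-i\eps L_{e_a}\phi_t\otimes\psi'+O(t^{-1}).
\end{align*}
The function $(\partial_j+u_j)\phi_t$ is exponentially small in $t$. Hence \eqref{vac} gives
\[
(D_tJ-JD')\psi'=-i\eps\sum_aL_{e_a}\phi_t\otimes\gamma(e_a)\psi'+\eps\,\phi_t\otimes(\kappa_t-\kappa')\psi'+O(t^{-1}).
\]
The right side is bounded, because $V_{e_a}=O(|v|)$ and $\kappa_t$ is bounded.

The operator $L_{e_a}$ is real and skew-symmetric, and $\phi_t$ is real. Thus $L_{e_a}\phi_t\perp\phi_t$, and $J^*$ annihilates the first term. The only monomials of $\kappa_t-\kappa'$ which survive compression by $P$ are those belonging to triples $e_a,x_j,y_j$. Their coefficients are $O(t^{-4})$, since $[e_a,y_j]$ and $[x_j,y_j]$ lie in $\fr a$. This proves \eqref{c1}.

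\emph{Step 5: proof of \eqref{c2} in case \textup{(a)}.} Let $\psi$ be smooth with $\|\psi\|_{D_t}=1$. It is invariant under $A_c\subset K$, so its spectral measure for $A$ is carried by the component $\xi+\fr c^\perp$. If $\xi'$ is the variable on this component, then $p(t^3y_j)$ is multiplication by $t^3\eps^{-1}\xi'(y_j)$.

Regard $\zeta_t$ as a function of $\xi'$, extended by zero outside the chart. By \eqref{xiv}, it equals $1$ on a ball about $\xi$ of radius at least $\eps/(Ct)$. Therefore
\begin{equation}\label{tail}
\|(1-\zeta_t)\psi\|\le Ct^{-2}N(\psi)\le Ct^{-1}.
\end{equation}
This estimate includes the component of $\psi$ in $\rho_1$.

Let $\Phi$ and $\Psi$ represent $\psi$ on the ball $|u|\le t$, where $|v|\le\eps/t$. In the rest of this step, errors are measured in $L^2$ of this ball. By \eqref{xiv} and \eqref{apriori}, we have $\||u|\Psi\|\le C$. Hence
\begin{equation}\label{pos}
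t^{-1}p(t^3y_j)\psi=\bigl(u_j+O(t^{-2}|u|^2)\bigr)\Psi=u_j\Psi+O(t^{-1}).
\end{equation}

At $\exp v$, the derivative $\partial/\partial v_j$ is the left invariant vector field of
\[
X_j(v)=\frac{1-e^{-\ad v}}{\ad v}\,x_j=x_j-\tfrac12[v,x_j]+O(|v|^2),
\]
and $f(X_j(v))=O(|v|^2)$. Thus
\[
-i\frac{\partial}{\partial u_j}\Phi(\exp v)=t^{-2}\Bigl(\bigl(p(X_j(v))+\eps^{-1}f(X_j(v))\bigr)\Phi\Bigr)(\exp v).
\]
By \eqref{kinv} and \eqref{apriori}, $\|p(X)\psi\|\le Ct^2$ for $X$ in a fixed basis of $\fr g$. The coefficients of $X_j(v)-x_j$ in this basis are $O(t^{-1})$. Differentiating the factor $w^{1/2}$ contributes $O(t^{-2})$. It follows that
\begin{equation}\label{mom}
-i\partial_j\Psi=t^{-1}p(t^{-1}x_j)\psi+O(t^{-1}).
\end{equation}
By \eqref{pos}, \eqref{mom} and \eqref{apriori},
\[
(\partial_j+u_j)(\zeta_t\Psi)=\zeta_t\,t^{-1}a_j\psi+O(t^{-1})=O(t^{-1/2}).
\]
Put $\psi'=P\int\phi\,\zeta_t\Psi\,du$. This vector is $K'$-invariant. By \eqref{apriori}, \eqref{osc} and \eqref{tail}, we have $\|\psi-J\psi'\|=O(t^{-1/2})$. This proves \eqref{c2}.
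\end{proof}

\begin{theorem}\label{real}
Let $(G,Z)$ be a pair, and let $f$ be elliptic.
\begin{enumerate}
\item[(i)] If $f$ is regular, there are $c>0$ and a nonempty open set of invariant metrics for which $D$ realizes $\pi_{f,W}$ with gap $c$, for every irreducible spinor module $W$ of level $1$.
\item[(ii)] For every invariant metric there are $c,\ell_0>0$ such that $D$ realizes $\pi_{f,W}$ with gap $c$, for every irreducible spinor module $W$ of level $\ell\ge\ell_0$.
\end{enumerate}
\end{theorem}
\begin{proof}
In both parts it suffices to find one metric. For (i), the estimate \eqref{lip} and Lemma \ref{compare} with $J=1$ then give all nearby metrics. For (ii), Corollary \ref{large} gives all metrics. We may assume that spinor modules exist, and we use induction on $\dim G$.

Suppose that $\fr g/\fr z$ is semisimple. The group $Z\cap G^0$ lies in the connected group $K\cap G^0$, so $\chi|_{Z\cap G^0}$ is determined by $\ell f$. The gap in Proposition \ref{ss} is therefore the same for all $\chi$ of a given level. For (i), take $t$ large in \eqref{split} and apply Lemma \ref{compare} with $J=1$. For (ii), take $t=1$ and apply Corollary \ref{large} to $D$ and $D-\eps\beta$.

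In cases (a) and (h), the pair $(G',Z')$ and the form $f'$ do not depend on $\ell$, $\chi$ or $W$. Apply the inductive hypothesis to them, and then use Proposition \ref{step} and \eqref{rec}.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:proofs}
Let $G,Z,f$ be as in the introduction. We may assume that $Z$ has a character $\chi$ with $d\chi=i\ell f|_{\fr z}$ for some $\ell\ge1$. The group $Z_1=\exp\{(X,-f(X));X\in\fr z\}$ is the identity component of the kernel of $(z,s)\mapsto\chi(z)e^{i\ell s}$, so it is closed in $G\times\R$. Then
\[
\bigl((G\times\R)/Z_1,\ (Z\times\R)/Z_1\bigr),\qquad Z_0=(0,1),
\]
is a pair. Its forms with value $1$ at $Z_0$ are the forms on $\fr g$ which agree with $f$ on $\fr z$. We let $s\in\R$ act by $e^{i\ell s}$. This identifies the orbits, Dirac operators and discrete series of $G$ with those of the pair.

We put $\pi_{\ell f,\tau}=\pi_{f,W}$ for $W=\overline{S\otimes\tau}$. The recursion \eqref{rec} can be carried out after dividing by the kernel of the character, and the quotient group depends only on $(G,Z,\chi)$. Hence $\pi_{\ell f,\tau}$ depends only on $\ell f$ and $\tau$.

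\begin{proof}[Proof of Theorem \ref{A}]
Take $\ell=1$. Theorem \ref{param}, applied for each $\chi$, gives the bijection. The remaining assertions follow from Theorem \ref{real}(i) and Lemmas \ref{geom} and \ref{left}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Part (i) follows from Theorem \ref{real}(ii) and Lemma \ref{left}.

For (ii), give $\mathcal L_\tau$ the connection defined by $i\ell f$ and by the Chern connection of the canonical bundle. Its curvature has type $(1,1)$, and this defines the holomorphic structure. The bundle with fiber $S\otimes\tau$ is $\bigwedge^{0,*}\otimes\mathcal L_\tau$. The Dirac operator and $\sqrt2(\bar\partial+\bar\partial^*)$ are symmetric, odd and invariant, and they have the same symbol. Locally, both are obtained from fixed operators by coupling to the connection $i\ell f$. Their difference is therefore an invariant odd Hermitian endomorphism $\beta$ of $\bigwedge^{0,*}$, independent of $\ell$ and $\tau$.

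By Corollary \ref{large} and the proof of Lemma \ref{left}, for large $\ell$ the operator $\bar\partial+\bar\partial^*$ has a gap, and its kernel is equivalent to $\cH(\ell f,\tau)$. The gap implies that $\bar\partial$ has closed range, so this kernel is the total $L^2$-cohomology.

Diagonalize $\omega$ with respect to the Hermitian metric. We get a basis with $r=0$ and $\mu=0$, in which $y_j=-Ix_j$ for exactly $q$ indices and $y_j=Ix_j$ for the others. The condition $\iota_j=1$ says that $d\bar z_j$ is present for an index of the first kind and absent for an index of the second kind. Thus $P$ annihilates all degrees other than $q$. The space of harmonic forms is graded by degree, and $P$ is injective on it by Corollary \ref{large}. Hence it lies in degree $q$.
\end{proof}

\begin{remark}\label{fail}
Let $G$ be the Iwasawa subgroup of $SU(2,1)$, identified with the unit ball of $\mathbb C^2$, and let $Z=\{e\}$. Let $\mathcal K$ be the canonical bundle, and let $if$ be the connection form of $\mathcal K^{1/6}$. Then $G(f)$ is trivial, so $f$ is regular elliptic. For the Bergman metric, the twisted spinor bundle is $\bigwedge^{0,*}\otimes\mathcal K^{2/3}$. It is $SU(2,1)$-homogeneous, and its parameter is that of the Hardy space, which is singular. By \cite[Theorem 9.3]{AS} there are no nonzero $L^2$ harmonic spinors. Hence we can drop neither the choice of metric in Theorem \ref{A} nor the condition on $\ell$ in Theorem \ref{B}.
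\end{remark}

\section{Application to bounded homogeneous domains}\label{sec:app}
Let $\mathcal D$ be a bounded homogeneous domain. As in \cite{Ar}, let $G$ be the identity component of a transitive algebraic group of automorphisms of $\mathcal D$, and let $B\subset G$ be a split solvable subgroup acting simply transitively. A $G$-equivariant holomorphic line bundle $L$ has an invariant Hermitian metric. In a $B$-invariant unitary frame, its Chern connection is given by $if_L$ with $f_L\in\fr b^*$. For the group $B$, the following statement should be compared with \cite{RV}.

\begin{corollary}
Suppose that the curvature of $L$ is nondegenerate with $q$ negative eigenvalues. For large integers $\ell$, the space $H^{0,k}_{(2)}(\mathcal D,L^\ell)$ vanishes for $k\ne q$. For $k=q$ it is an irreducible representation of $G$ which remains irreducible on $B$. Two such representations, for $L$ and $L'$, are equivalent on $B$ if and only if $f_L$ and $f_{L'}$ lie in the same coadjoint orbit.
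\end{corollary}
\begin{proof}
The stabilizer $B(f_L)$ is discrete and connected, hence trivial. The bundle $L^\ell$ differs from the bundle of Theorem \ref{B} by a fixed invariant connection form. This only changes $\beta$ in the proof of that theorem, so the cohomology is the representation of $B$ attached to $\ell f_L$. All points of the ray $\R_{>0}f_L$ have open orbits, so they lie in one orbit. The last assertion follows from Theorem \ref{A}.
\end{proof}

We now consider the non-symmetric domain studied in \cite[Section 6]{Ar}:
\[
\mathcal D=\left\{z=\begin{bmatrix}z_1&0&z_4\\0&z_2&z_5\\z_4&z_5&z_3\end{bmatrix};\ \operatorname{Im}z\gg0\right\}.
\]
Let $G$ be the identity component of its automorphism group. The generators found by Geatti \cite{Ge} show that
\[
G\simeq(SL(2,\R)\times SL(2,\R)\times\R_{>0})\ltimes N,
\]
where $N$ is the five-dimensional Heisenberg group. This group is neither unimodular nor solvable.

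We use the basis of \cite[Section 6]{Ar}. For $k=1,2$, the $k$-th copy of $\fr{sl}(2,\R)$ is spanned by $A_k,E_k,W_k$, and it acts on $\langle A_{3,k},E_{3,k}\rangle\subset\fr n$ by the standard representation. The center of $\fr n$ is $\R E_3$, and $A_3$ generates the dilations, with $[A_3,E_3]=E_3$. The stabilizer $K$ of $iI_3$ is the torus generated by $W_1$ and $W_2$, both of period $2\pi$. Consider the $K$-fixed forms
\[
\xi(x,n,n')=xE_3^*+\frac n2(2W_1^*-E_1^*)+\frac{n'}2(2W_2^*-E_2^*).
\]

\begin{theorem}
The discrete series of $G$ consists of pairwise inequivalent representations $\pi(x,n,n')$, attached to the forms $\xi(x,n,n')$ with $x=\pm1$ and $n,n'\in\frac12+\mathbb Z$. Each of them is a space of $L^2$ harmonic spinors on $\mathcal D$ for a $G$-invariant metric. Given $(x,n,n')$, for all large odd $\ell$ the representation $\pi(x,\ell n,\ell n')$ is the $L^2$-cohomology of an equivariant holomorphic line bundle over $\mathcal D$, in degree
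\[
q=\tfrac32(1+x)+\tfrac12(1-\operatorname{sgn}n)+\tfrac12(1-\operatorname{sgn}n').
\]
\end{theorem}
\begin{proof}
Let $f$ be elliptic. Then $f(E_3)\ne0$, since otherwise $G(f)$ contains $\exp\R E_3$. Conjugating by $\R_{>0}\ltimes N$, we can arrange that $f(E_3)=\pm1$ and that $f$ vanishes on $A_3$, $A_{3,k}$ and $E_{3,k}$. The remaining freedom is conjugation by $SL(2,\R)^2$. The stabilizer is compact exactly when both components of $f$ in $\fr{sl}(2,\R)^*$ are nonzero and elliptic. Thus every elliptic orbit contains exactly one form $\xi(x,n,n')$ with $x=\pm1$ and $nn'\ne0$. Its stabilizer is $K$, so the orbit is $G/K=\mathcal D$.

Up to a common sign, the weights of $K$ on the holomorphic tangent space are $(2,0)$, $(0,2)$, $(0,0)$, $(1,0)$ and $(0,1)$. Their sum is $(3,3)$. Hence $X(\xi(x,n,n'))$ is nonempty exactly when $n,n'\in\frac12+\mathbb Z$, and then it has one element. Theorem \ref{A} gives the first two assertions.

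The form $\omega$ has type $(1,1)$. The Hermitian form $\omega(X,IX)$ is diagonal in the basis $E_1,E_2,E_3,E_{3,1},E_{3,2}$, with entries $n/2$, $n'/2$, $-x$, $-2x$, $-2x$. Theorem \ref{B} gives the last assertion.
\end{proof}

Only one of the eight sign patterns, namely $x=-1$ and $n,n'>0$, gives $q=0$, the case of holomorphic sections. The other seven occur in the degrees $1$ to $5$.

\end{document}
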